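\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\newtheorem{que}[prop]{Question}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\mld}{\mathrm{mld}}
\newcommand{\vol}{\mathrm{vol}}
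\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Spec}{\mathbf{Spec}}
\newcommand{\ddiv}{\mathrm{div}}

\title[Boundedness of degenerations]{On boundedness of degenerations and denominators along log canonical places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the dual complex of a projective simple normal crossing degeneration of rationally connected varieties determines the multiplicities of the special fibre up to finitely many possibilities. The same holds for Calabi--Yau degenerations, up to a common factor. The general fibre is not assumed to lie in a bounded family. As a consequence we obtain a uniform semistable reduction theorem. The main ingredient is a boundedness theorem for singularities, in which the usual lower bound on the local volume is replaced by an upper bound on the number of divisors with small log discrepancy.
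\end{abstract}

\maketitle

\section{Introduction}

Klt singularities with local volume bounded away from zero are bounded up to special degeneration. Zhuang \cite{Zhu24} proved this in dimension three, and in all dimensions when there is a Koll\'ar component of bounded log discrepancy. The general case is due to Xu and Zhuang \cite{XZ24}. Lower bounds on local volumes have since become a tool for controlling the singularities in a minimal model program (MMP), see \cite{HQZ25,Has26}. In those applications the lower bound comes from a big divisor. For an arbitrary MMP no such bound is known. What is always available is a much cruder invariant, going back to Shokurov's difficulty \cite{Sho85}: the number of divisors with small log discrepancy never increases.

In this paper we show that, along log canonical places, this count can do the work of the local volume. We apply this to degenerations, where there is no big divisor to start from.

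An \emph{snc degeneration} of dimension $n$ is a projective morphism $f\colon Y\to C$ with connected fibres from a smooth $n$-fold onto a smooth pointed curve $0\in C$, such that
\[
f^*(0)=\sum m_iE_i
\]
has simple normal crossing support $E=\sum E_i$. Its \emph{strata} are the irreducible components of the intersections $E_{i_1}\cap\dots\cap E_{i_r}$, $r\ge 1$; they correspond to the cells of the dual complex. For degenerations of curves, the possible multiplicities $m_i$ were studied by Kodaira \cite{Kod63} and by Artin and Winters \cite{AW71}, who made a finiteness theorem for these numerical data the basis of their proof of stable reduction. In that case the relations $\sum_i m_i(E_i\cdot E_j)=0$ can essentially be read from the dual graph. In higher dimensions the dual complex does not record any intersection numbers, and in general it does not bound the multiplicities, even when it is a segment (Example \ref{ex:cone}). Our main result is that it does bound them for rationally connected and Calabi--Yau fibres.

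\begin{thm}[=Theorem \ref{thm:degeneration}]\label{main:degeneration}
Let $n,N\in\bN^*$. Let $Y\to C$ be an snc degeneration of dimension $n$ with at most $N$ strata. Let $F$ be a very general fibre, and let $Q$ be a smooth projective model of the base of its maximal rationally connected fibration.
\begin{enumerate}
\item If $F$ is rationally connected, then every $m_i$ is bounded in terms of $n$ and $N$.
\item If $Q$ has numerical Kodaira dimension zero, for instance if $K_F\sim_\bQ 0$, then every $m_i/\gcd(m_1,m_2,\dots)$ is bounded in terms of $n$ and $N$.
\item If $Q$ is of general type with $\vol(K_Q)\le v$, then every $m_i$ is bounded in terms of $n$, $N$ and $v$.
\end{enumerate}
\end{thm}

Nothing is assumed about polarizations, Betti numbers or Picard numbers. Rationally connected varieties are not even birationally bounded, so there is no moduli space from which the theorem could be deduced. The closest earlier result that we know is Birkar's bound on the multiplicities of $\varepsilon$-lc Fano type fibrations \cite{Bir23b} (see also \cite{CZ22}), which is one of our inputs. It concerns models on which the anticanonical class is positive, while an snc model has no such positivity.

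In the Calabi--Yau case we also control the canonical class. This gives a finite list of numerical types for each dual complex, in the spirit of Kodaira's table.

\begin{cor}[=Corollaries \ref{cor:weights} and \ref{cor:semistable}]\label{main:cor}
Let $Y\to C$ be an snc degeneration of dimension $n$ with at most $N$ strata.
\begin{enumerate}
\item If $K_F\sim_\bQ0$, write $K_Y+E\sim_\bQ\sum\nu_iE_i$ near $E$ with $\min\nu_i=0$. Then $(\nu_i)$ belongs to a finite set depending only on $n$ and $N$.
\item If $F$ is rationally connected, a hyperk\"ahler manifold, or a strict Calabi--Yau manifold of even dimension, then $Y\to C$ has a semistable model after a base change whose degree is bounded in terms of $n$ and $N$.
\end{enumerate}
\end{cor}

The proof rests on the following statement about singularities.

\begin{thm}[=Theorem \ref{thm:denominators}]\label{main:denominators}
Let $n\in\bN^*$ and $0<\delta\le 1$. Then there exists $\eta_0=\eta_0(n,\delta)>0$ such that for any rational $0<\eta\le\eta_0$ and any $\varepsilon,R>0$ there is some $I\in\bN^*$ with the following property. Let $X$ be a $\bQ$-Gorenstein variety of dimension at most $n$ and let $D$ be a reduced $\bQ$-Cartier divisor. Assume that $(X,(1-\eta)D)$ is $\varepsilon$-lc and has at most $R$ divisors of log discrepancy less than $\delta$. Then every divisor $P$ over $X$ with $A_{X,D}(P)<\frac1I$ is an lc place of $(X,D)$, and
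\[
I\cdot\ord_P(G)\in\bZ
\]
for every $\bQ$-Cartier Weil divisor $G$ on $X$.
\end{thm}

It is essential that $\eta_0$ does not depend on $\varepsilon$ or $R$. Because of this, the hypothesis holds for a log smooth pair with boundedly many strata, and it persists along every $(K_X+(1-\eta)D)$-MMP, however many flips occur. The theorem also gives a variant of \cite[Theorem 1.5]{Zhu24} in which the volume assumption is replaced by a count of lc places (Corollary \ref{cor:plt}).

Theorem \ref{main:denominators} only sees divisors whose log discrepancy is close to zero. We are not able to extend it to larger log discrepancies (Question \ref{que:level one}), and in particular it does not settle the ACC conjecture for minimal log discrepancies. Its proof uses the recent solution \cite{OAI26} of the Birkar--Shokurov conjecture on Cartier sections, and our constants are not effective.

\subsection{Outline of proofs}

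Suppose that Theorem \ref{main:denominators} fails, so that the denominator of $\ord_P(G)$ is large. We consider the total space $V$ of a sum of three orbifold line bundles on $X$, built from multiples of $G$ and from $K_X$. When a valuation is lifted from $X$ to the zero section of $V$, its log discrepancy increases by three fractional parts. Since only boundedly many valuations have small log discrepancy, we can choose the line bundles so that each of them acquires a large fractional part. By \cite{OAI26} and the ACC for log canonical thresholds, the pair $(V,D_V)$ then has a uniform gap in its log discrepancies at the relevant point. On the other hand, Kronecker's theorem gives a multiple of $\ord_P$ whose three fractional parts are all small. This is a contradiction.

Several ingredients have precedents. Limits of finite subgroups of a torus were used for toric singularities by Lawrence \cite{Law91} and Borisov \cite{Bor97}, and Theorem \ref{main:denominators} is in the spirit of Hensley's theorem \cite{Hen83} on lattice polytopes with few interior lattice points. Equidistribution modulo one is used to bound Cartier indices in \cite{HW26}, following work of OpenAI, by a different mechanism. We round coefficients up to one as in \cite[Lemma 5.5]{Zhu24}.

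To prove Theorem \ref{main:degeneration} we run a $(K_Y+(1-\eta)E)$-MMP over $C$. We have no control over the flips, but we do not need any. Whenever a component of the special fibre is contracted, Theorem \ref{main:denominators} and the boundedness of $\varepsilon$-lc Fano varieties express its multiplicity as one of finitely many linear combinations of the remaining ones. If the MMP ends with a Mori fibre space, we show that the base again has few divisors of small log discrepancy, and we continue on the base.

\section{Preliminaries}

\subsection{Notation and conventions}

We work over $\bC$, all varieties are quasi-projective, and our terminology is that of \cite{KM98,Kol13}. Boundaries have rational coefficients, and a Weil divisor has integer coefficients.

We write $A_{X,\Delta}(P)$ for the log discrepancy of a prime divisor $P$ over $X$. A pair is \emph{$\varepsilon$-lc} if $A_{X,\Delta}(P)\ge\varepsilon$ for all $P$, and a plt pair is \emph{$\varepsilon$-plt} if this holds for all exceptional $P$. For a possibly non-closed point $\xi\in X$, we denote by $\mld(\xi,X,\Delta)$ the infimum of $A_{X,\Delta}(P)$ over the divisors with center $\xi$.

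An \emph{integral valuation} on $X$ is a valuation $w=j\cdot\ord_P$, where $P$ is a divisor over $X$ and $j\in\bN^*$. We set $A_{X,\Delta}(w)=jA_{X,\Delta}(P)$. If $K_X$ is $\bQ$-Cartier, then the definition of the log discrepancy gives
\begin{equation}\label{eq:mod Z}
w(K_X)\equiv -A_X(w)\pmod{\bZ}.
\end{equation}

\subsection{Boundedness results}

We state the boundedness theorems that we use. The first is the case of the identity morphism in the main theorem of \cite{OAI26}.

\begin{thm}[\cite{OAI26}]\label{thm:cartier}
For $d\in\bN^*$ and $\sigma>0$ there exists $\tau>0$ with the following property. If $(V,B)$ is a $\sigma$-lc pair of positive dimension at most $d$ and $\xi\in V$ is a closed point, then near $\xi$ there is an effective Cartier divisor $H\ni\xi$ such that $(V,B+\tau H)$ is lc.
\end{thm}

The second is a special case of the ACC for log canonical thresholds.

\begin{thm}[{\cite[Theorem 1.1]{HMX14}}]\label{thm:acc}
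For $d\in\bN^*$ and rational $\tau\in[0,1]$ there exists $\eta>0$ with the following property. Let $V$ be $\bQ$-Gorenstein of dimension at most $d$, and let $D,H$ be effective $\bQ$-Cartier Weil divisors. If $(V,(1-\eta)D+\tau H)$ is lc, then so is $(V,D+\tau H)$.
\end{thm}

Let $h\colon X\to Z$ be a contraction and let $(X,\Delta)$ be a klt pair with $K_X+\Delta\sim_{\bQ,Z}0$. For a divisor $P$ over $Z$ put
\begin{equation}\label{eq:discriminant}
b(P)=\min\left\{\frac{A_{X,\Delta}(P')}{e}\ \Big|\ \ord_{P'}|_{\bC(Z)}=e\cdot\ord_P,\ e>0\right\}.
\end{equation}
By the canonical bundle formula \cite{Amb04}, $b$ is the log discrepancy function of a generalized pair $(Z,\Delta_Z+M_Z)$, where $\Delta_Z=\sum_{P\subseteq Z}(1-b(P))P\ge0$ and $M_Z$ is the pushforward of a nef divisor. If $Z$ is $\bQ$-factorial, the negativity lemma therefore gives
\begin{equation}\label{eq:drop moduli}
A_{Z,\Delta_Z}(P)\ge b(P).
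\end{equation}

\begin{thm}[Birkar]\label{thm:birkar}
Let $n\in\bN^*$ and $\varepsilon>0$.
\begin{enumerate}
\item \cite[Theorem 1.1]{Bir21} The $\varepsilon$-lc Fano varieties of dimension at most $n$ form a bounded family.
\item \cite[Theorem 1.1]{Bir23b} There exists $0<\rho(n,\varepsilon)\le\varepsilon$ with the following property. In the above setting, if $\dim X\le n$, $(X,\Delta)$ is $\varepsilon$-lc and $-K_X$ is big over $Z$, then $b(P)\ge\rho(n,\varepsilon)$ for all $P$.
\item \cite[Theorem 1.1]{Bir23a} There exists $m=m(n,\varepsilon)$ with the following property. If $S$ is a projective $\varepsilon$-lc variety of dimension at most $n$ and $L$ is a nef and big Weil divisor with $L-K_S$ pseudo-effective, then $|mL|$ defines a birational map.
\end{enumerate}
\end{thm}

\subsection{Divisors of small log discrepancy}

\begin{defn}\label{defn:type}
Let $X$ be a normal $\bQ$-Gorenstein variety and let $D$ be a reduced $\bQ$-Cartier divisor. We say that $(X,D)$ is \emph{of type $(\eta,\varepsilon,\delta,R)$} if $(X,(1-\eta)D)$ is $\varepsilon$-lc and there are at most $R$ divisors $P$ over $X$, exceptional or not, with
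\[
A_{X,(1-\eta)D}(P)<\delta.
\]
We call these the \emph{small} divisors.
\end{defn}

The type is preserved by any birational modification that does not decrease the log discrepancies of $(X,(1-\eta)D)$. This applies to flips and divisorial contractions of extremal rays on which $K_X+(1-\eta)D$ is negative or zero.

\begin{lem}\label{lem:snc type}
Let $Y$ be smooth of dimension $n$, let $E$ be an snc divisor with at most $N$ strata, and let $0<\eta<1$. Then $(Y,E)$ is of type $(\eta,\eta,1,N\eta^{-n})$, and all small divisors are centered in $E$.
\end{lem}

\begin{proof}
We have $A_{Y,(1-\eta)E}(P)=A_{Y,E}(P)+\eta\cdot\ord_P(E)$, and $A_{Y,E}(P)$ is a non-negative integer. It vanishes only if $\ord_P$ is monomial at the generic point of a stratum, say with weights $k_1,\dots,k_r\in\bN^*$. In that case the log discrepancy equals $\eta(k_1+\dots+k_r)\ge\eta$. It is less than $1$ for at most $\eta^{-n}$ choices of weights.
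\end{proof}

\subsection{Orbifold vector bundles}\label{sect:bundle}

Let $X$ be normal and $\bQ$-Gorenstein, and let $G_1,G_2,G_3$ be $\bQ$-Cartier Weil divisors. Consider
\[
p\colon V=\Spec_X\bigoplus_{m\in\bN^3}\cO_X\Big(-\sum m_kG_k\Big)\,y^m\longrightarrow X
\]
with its action of $T=\bG_m^3$. Locally over $X$ it is the quotient of $\tX\times\bA^3$ by a finite group acting freely in codimension one, where $\tX$ is the simultaneous index one cover of the $G_k$ (see \cite[Lemma-Definition 2.15]{Zhu24}). Thus $V$ is normal and $\bQ$-Gorenstein, and the pullback of a reduced $\bQ$-Cartier divisor is reduced. The coordinate hyperplanes $Z_k\subseteq V$ satisfy
\[
Z_k=\ddiv(y_k)+p^*G_k,\qquad K_V+Z_1+Z_2+Z_3=p^*K_X,
\]
where $K_V$ is computed from $K_X$ by wedging with $\frac{dy_1}{y_1}\wedge\frac{dy_2}{y_2}\wedge\frac{dy_3}{y_3}$. Their intersection is the zero section.

\begin{lem}\label{lem:bundle}
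The $T$-invariant integral valuations on $V$ correspond to the nonzero tuples $(w,a_1,a_2,a_3)$, where $w$ is an integral valuation on $X$ or the trivial valuation, and
\[
a_k\ge0,\qquad a_k\equiv w(G_k)\pmod\bZ .
\]
The center lies on the zero section if and only if all $a_k>0$. For any $\bQ$-Cartier $\bQ$-divisor $\Delta$ on $X$ we have
\[
A_{V,p^*\Delta}(w,a)=A_{X,\Delta}(w)+a_1+a_2+a_3.
\]
\end{lem}

\begin{proof}
A $T$-invariant $\bZ$-valued valuation $u$ of $\bC(X)(y_1,y_2,y_3)$ has the form
\[
u\Big(\sum f_my^m\Big)=\min_m\Big(w(f_m)+\sum m_k\,u(y_k)\Big),
\]
where $w=u|_{\bC(X)}$ and the integers $u(y_k)$ are arbitrary. If it is nontrivial, it is divisorial exactly when $w$ is divisorial or trivial. Put $a_k=u(y_k)+w(G_k)$. Then $u$ has a center on $V$ if and only if $w$ has a center on $X$ and all $a_k\ge0$, and in that case $a_k=u(Z_k)$.

If $w$ is a multiple of $\ord_P$ and $z$ is a local equation of $P$, then $u$ is monomial in $z,y_1,y_2,y_3$. Computing with the logarithmic form above gives $A_{V,p^*\Delta+\sum Z_k}(u)=A_{X,\Delta}(w)$. The same holds when $w$ is trivial, both sides being zero. This is the stated formula.
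\end{proof}

\section{Denominators along lc places}

In this section we prove Theorem \ref{main:denominators}.

\subsection{A gap lemma}

We first show that a lower bound on the minimal log discrepancy survives, in a weaker form, when coefficients close to one are rounded up.

\begin{lem}\label{lem:gap}
Let $d\in\bN^*$ and $0<\sigma\le\frac12$. Then there exist rational numbers $\tau,\eta_1>0$ with the following property. Let $V$ be a $\sigma$-lc variety of dimension at most $d$, let $D$ be a reduced $\bQ$-Cartier divisor, and let $\xi\in V$ be a point of codimension at least two. If $(V,(1-\eta_1)D)$ is lc and $\mld(\xi,V,(1-\eta_1)D)\ge\sigma$, then
\[
\mld(\xi,V,D)\ge\tau.
\]
\end{lem}

\begin{proof}
Take a rational $\tau\le1$ as in Theorem \ref{thm:cartier}, and then take $\eta_1<1$ as in Theorem \ref{thm:acc}. After cutting by general hyperplanes, we may assume that $\xi$ is a closed point, with maximal ideal $\fm$. We may also assume that $V$ is affine and $rD=\ddiv(\phi)$ for some $r\in\bN^*$.

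Let $c=\frac{1-\eta_1}{r}$ and $\fa_M=(\phi)+\fm^M$. For every divisor $P$ over $V$ we have
\[
A_V(P)-c\cdot\ord_P(\fa_M)\ge\sigma.
\]
Indeed, if $P$ has center $\xi$, this follows from $\phi\in\fa_M$ and the assumption on the mld. Otherwise $\ord_P(\fa_M)=0$, and we use that $V$ is $\sigma$-lc. Let $B_M=\frac cs\sum_{l=1}^s\ddiv(\phi_l)$, where $s\ge2$ and the $\phi_l\in\fa_M$ are general. By Bertini's theorem on a log resolution of $\fa_M$, the pair $(V,B_M)$ is $\sigma$-lc. Applying Theorem \ref{thm:cartier} to it, we get
\[
A_V(P)\ge c\cdot\ord_P(\fa_M)+\tau\cdot\ord_P(\fm)
\]
for all $P$ with center $\xi$. For a fixed such $P$ we have $\ord_P(\fa_M)=\ord_P(\phi)$ when $M\gg0$. Hence $(V,(1-\eta_1)D+\fm^\tau)$ is lc. It follows that $(V,(1-\eta_1)D+\tau H)$ is lc for the divisor $H$ of a general element of $\fm$. By Theorem \ref{thm:acc}, so is $(V,D+\tau H)$. Thus $A_{V,D}(P)\ge\tau\cdot\ord_P(H)\ge\tau$ whenever $P$ has center $\xi$.
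\end{proof}

\subsection{Bounding the denominators}

\begin{thm}\label{thm:denominators}
Let $n\in\bN^*$ and $0<\delta\le1$. Then there exists $0<\eta_0(n,\delta)\le\frac\delta2$ such that for any rational $0<\eta\le\eta_0$ and any $\varepsilon,R>0$ there is some $I\in\bN^*$ with the following property. If $(X,D)$ is of type $(\eta,\varepsilon,\delta,R)$ and $\dim X\le n$, then $(X,D)$ is lc, and for every divisor $P$ over $X$ with $A_{X,D}(P)<\frac1I$ and every $\bQ$-Cartier Weil divisor $G$ on $X$ we have
\[
I\cdot\ord_P(G)\in\bZ.
\]
In particular, $A_{X,D}(P)=0$.
\end{thm}

\begin{proof}
Let $\sigma=\frac\delta2$, and let $\tau,\eta_1$ be given by Lemma \ref{lem:gap} with $d=n+3$. We take $\eta_0\le\min\{\eta_1,\sigma\}$ small enough that $(X,D)$ is lc by Theorem \ref{thm:acc}. The last assertion follows from the previous one with $G=K_X+D$, by \eqref{eq:mod Z}.

Suppose that no $I$ works. Taking a counterexample for $I=i!$ for each $i$, we get a sequence $(X,D,P,G)$ such that $A_{X,D}(P)\to0$ and the denominator of $\ord_P(G)$ tends to infinity. We omit the index $i$ and pass to subsequences freely.

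\medskip
\emph{Step 1: a limit subgroup.}
Let $w_0=\ord_P$, and let $w_1,\dots,w_s$ be all the integral valuations with $A_{X,(1-\eta)D}(w_l)<\delta$; the valuation $w_0$ may be one of them. We have $s\le R/\varepsilon$, so we may assume that $s$ is constant. Put
\[
\theta=\big(w_0(G),\dots,w_s(G)\big)\in(\bR/\bZ)^{s+1}.
\]
We may assume the following:
\begin{itemize}
\item the finite groups $\bZ\theta$ converge in the Hausdorff metric to a closed subgroup $\mathcal H\subseteq(\bR/\bZ)^{s+1}$;
\item $w_0(K_X)$ converges modulo $\bZ$ to some $\kappa\in\bR$;
\item for each $l$, the order of $w_l(G)$ in $\bR/\bZ$ either is constant or tends to infinity.
\end{itemize}
We call the index $l$ \emph{torsion} in the first case and \emph{free} in the second. The index $0$ is free.

Let $\fh\subseteq\bR^{s+1}$ be the Lie algebra of $\mathcal H$. If $l$ is torsion, the $l$-th projection of $\mathcal H$ is finite, so the $l$-th coordinate vanishes on $\fh$. If $l$ is free, this projection is the whole circle. As $\mathcal H$ has finitely many components, the $l$-th coordinate is then nonzero on $\fh$.

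\medskip
\emph{Step 2: three divisors.}
Choose $\alpha^1,\alpha^2,\alpha^3\in\fh$ such that
\begin{enumerate}
\item[(a)] $|\alpha^k_l|<\min\{\varepsilon,\frac14\}$ for all $k$ and $l$;
\item[(b)] $\alpha^1_l\alpha^2_l<0$ for every free index $l$;
\item[(c)] $1,\ \alpha^1_0,\ \alpha^2_0,\ \alpha^3_0+\kappa$ are linearly independent over $\bQ$.
\end{enumerate}
Conditions (a) and (b) define an open subset of $\fh^3$, which contains $(\alpha,-\alpha,0)$ for a small general $\alpha\in\fh$. Since the index $0$ is free, (c) only removes countably many proper affine subspaces. So such a choice exists.

By the definition of $\mathcal H$, there are integers $c_1,c_2,c_3$, depending on $i$, and vectors $\beta^k\in\bR^{s+1}$ such that
\[
c_k\theta\equiv\beta^k\pmod{\bZ^{s+1}}\qquad\text{and}\qquad\beta^k\to\alpha^k.
\]
For $i\gg0$ the $\beta^k$ satisfy (a) and (b). Moreover $\beta^k_l=0$ for every torsion index $l$, since these numbers tend to zero and have bounded denominators. Let $p\colon V\to X$ be the variety constructed in Section \ref{sect:bundle} from
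\[
G_1=c_1G,\qquad G_2=c_2G,\qquad G_3=c_3G+K_X.
\]
Let $D_V=p^*D$, and let $\xi$ be the point of the zero section over the center of $P$.

\medskip
\emph{Step 3: Lemma \ref{lem:gap} applies to $\xi\in(V,D_V)$.}
By taking a $T$-equivariant log resolution of $(V,D_V)$ and of the ideal of $\overline\xi$, it is enough to test the hypotheses on the valuations $(w,a)$ of Lemma \ref{lem:bundle}. That lemma shows at once that $(V,D_V)$ is lc.

We check that $V$ is $\sigma$-lc. If $w$ is trivial, then the $a_k$ are integers, not all zero, and $A_V(w,a)\ge1$. If $A_X(w)\ge\sigma$ there is nothing to prove. In the remaining case $w=w_l$ for some $l\ge1$, and $\varepsilon\le A_X(w)<\frac12$. By \eqref{eq:mod Z} we have $a_3\equiv\beta^3_l-A_X(w)$, and by (a) the right hand side lies in $(-1,0)$. Hence
\[
A_V(w,a)\ge A_X(w)+a_3\ge1+\beta^3_l>\tfrac34.
\]

Next we check that $\mld(\xi,V,(1-\eta_1)D_V)\ge\sigma$. If $(w,a)$ has center $\xi$, then $w$ is nontrivial and all $a_k>0$. Since $\eta\le\eta_1$, its log discrepancy is at least
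\[
A_{X,(1-\eta)D}(w)+a_1+a_2+a_3.
\]
This is at least $\delta$ unless $w=w_l$ for some $l\ge1$. If $l$ is torsion, then $a_1$ is a positive integer. If $l$ is free, then one of $\beta^1_l,\beta^2_l$ lies in $(-\frac14,0)$, so one of $a_1,a_2$ exceeds $\frac34$. This proves the claim, and Lemma \ref{lem:gap} gives
\begin{equation}\label{eq:mld>=tau}
\mld(\xi,V,D_V)\ge\tau\qquad\text{for } i\gg0.
\end{equation}

\medskip
\emph{Step 4: the contradiction.}
By (c) and Kronecker's theorem, there is some $j\in\bN^*$, independent of $i$, such that the fractional parts of $j\alpha^1_0$, $j\alpha^2_0$ and $j(\alpha^3_0+\kappa)$ all lie in $(0,\frac\tau4)$. For $i\gg0$ the same holds for the fractional parts $a_k$ of $jw_0(G_k)$. The integral valuation $(jw_0,a)$ then has center $\xi$, and
\[
A_{V,D_V}(jw_0,a)<j\cdot A_{X,D}(P)+\tfrac34\tau.
\]
Since $A_{X,D}(P)\to0$, this contradicts \eqref{eq:mld>=tau}.
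\end{proof}

\subsection{Plt blowups}

We record a direct application to the boundedness of klt singularities; it is not needed later. We use the terminology of \cite[Section 2]{Zhu24}. Recall that every Koll\'ar component is an lc place of an $N$-complement, with $N$ depending only on the dimension.

\begin{cor}\label{cor:plt}
Let $n,N\in\bN^*$. Then there exists $c=c(n,N)>0$ with the following property. Let $\varepsilon,R>0$ and $A\ge1$. Let $x\in X$ be an $n$-dimensional $\varepsilon$-lc singularity with an $N$-complement $B$. Assume that
\begin{enumerate}
\item some Koll\'ar component $S$ over $x$ with $A_X(S)\le A$ is an lc place of $(X,B)$, and
\item $(X,B)$ has at most $R$ lc places $P$ with $A_X(P)\le cA$.
\end{enumerate}
Then the blowup that extracts $S$ is $\frac1I$-plt for some $I=I(n,N,\varepsilon,A,R)$. In particular, such singularities are bounded up to special degeneration.
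\end{cor}

\begin{proof}
Let $\delta=\frac1{2N}$, fix a rational $0<\eta\le\eta_0(n,\delta)$, and put $c=\frac\delta\eta$ and $\lambda=\frac\eta A\le\frac12$. Let $\pi\colon X'\to X$ extract $S$. Then $\pi^*(K_X+(1-\lambda)B)\ge K_{X'}+(1-\eta)S$, so
\[
A_{X',(1-\eta)S}(P)\ge(1-\lambda)A_{X,B}(P)+\lambda A_X(P).
\]
Since $A_{X,B}(P)\in\frac1N\bZ$, this shows that $(X',S)$ is of type $(\eta,\lambda\varepsilon,\delta,R)$. It is plt, hence $\frac1I$-plt by Theorem \ref{thm:denominators}. The last statement follows from \cite[Lemma 2.19]{Zhu24}.
\end{proof}

\section{Steps of the minimal model program}

In this section we study the two kinds of steps that affect the multiplicities of a special fibre.

\subsection{Divisorial contractions}

Throughout this subsection, $X$ is $\bQ$-factorial of dimension at most $n$, and $(X,D)$ is of type $(\eta,\varepsilon,\delta,R)$ with $\eta\le\eta_0(n,\delta)$. We let $I$ be as in Theorem \ref{thm:denominators} and put $J=I\cdot I!$.

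A component of $D$ need not be normal, and we have no bound on Cartier indices along it. The next lemma provides a substitute.

\begin{lem}\label{lem:adjunction}
Let $E$ be a component of $D$. Then there is a projective birational morphism $\mu\colon S\to E$ from a $\bQ$-factorial $\frac1I$-lc variety such that
\begin{enumerate}
\item $\mu^*(K_X+E)\sim_\bQ K_S+\Theta$ for some $\Theta\ge0$, and
\item for every Weil divisor $G$ on $X$, the class $J\mu^*G$ is $\bQ$-linearly equivalent to a Weil divisor on $S$.
\end{enumerate}
\end{lem}

\begin{proof}
The pair $(X,E)$ is lc, and $A_{X,E}\ge A_{X,D}$. If $A_{X,E}(P)<\frac1I$, then Theorem \ref{thm:denominators} with $G=K_X+E$ gives $I\cdot A_{X,E}(P)\in\bZ$. Thus every log discrepancy of $(X,E)$ is either $0$ or at least $\frac1I$.

Let $\pi\colon\tX\to X$ be a $\bQ$-factorial dlt modification of $(X,E)$, so that
\[
K_{\tX}+\tE+\Sigma=\pi^*(K_X+E)
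\]
with $\Sigma$ the reduced exceptional divisor. The components of $\Sigma$ are lc places of $(X,D)$. So by Theorem \ref{thm:denominators}, $I\pi^*G$ has integer coefficients for every Weil divisor $G$.

For $P$ exceptional over $\tX$ we have $A_{\tX,\tE}(P)=A_{X,E}(P)+\ord_P(\Sigma)$. If $A_{X,E}(P)=0$, then the center of $P$ is the generic point of an snc stratum of codimension at least two, and $\ord_P(\Sigma)\ge1$. Hence $(\tX,\tE)$ is $\frac1I$-plt. By adjunction, $\tE$ is normal and $(\tE,\Diff_{\tE}(0))$ is $\frac1I$-lc.

At a codimension one point of $\tE$, the variety $\tX$ has a cyclic quotient singularity of some order $m$, and the different has coefficient $1-\frac1m$ (see \cite[Section 3.3]{Kol13}). Thus $m\le I$. It follows that $J\pi^*G$ is Cartier at all these points, so it restricts to the class of a Weil divisor on $\tE$. We take for $S$ a small $\bQ$-factorial modification of $\tE$ and for $\Theta$ the strict transform of the different.
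\end{proof}

\begin{prop}\label{prop:contraction}
Let $g\colon X\to X'$ be a divisorial contraction of an extremal ray on which $K_X+(1-\eta)D$ is negative or zero. Assume that its exceptional divisor $E$ is a component of $D$, and write $D'=g_*D=\sum D'_l$. Then the numbers
\[
\ord_E(D'_l)\qquad\text{and}\qquad A_{X',D'}(E)
\]
belong to a finite set of rational numbers depending only on $n,\eta,\varepsilon,\delta$ and $R$.
\end{prop}

\begin{proof}
Write $D=E+\sum D_l$, and let $\gamma$ be a curve contracted by $g$. Then $E\cdot\gamma<0$. Since such curves cover $E$ and are numerically proportional, we also have $D_l\cdot\gamma\ge0$. The assumption on the ray says that
\begin{equation}\label{eq:ray}
0<\eta\,(-E\cdot\gamma)+(1-\eta)\sum_l D_l\cdot\gamma\le-(K_X+E)\cdot\gamma.
\end{equation}
We will find one such curve with bounded intersection numbers.

Let $\mu\colon S\to E$ be as in Lemma \ref{lem:adjunction}. By \eqref{eq:ray}, $-(K_S+\Theta)$ is big over $g(E)$, and the fibres of $S\to g(E)$ have positive dimension. So $K_S$ is not pseudo-effective over $g(E)$. By \cite[Corollary 1.3.3]{BCHM10}, some $K_S$-MMP over $g(E)$ ends with a Mori fibre space $S'\to S''$. Its general fibre $\Phi$ is a $\frac1I$-lc Fano variety. By Theorem \ref{thm:birkar}(1), there is a very ample divisor on $\Phi$ whose complete intersection curves have anticanonical degree at most some $M=M(n,I)$.

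Outside a subset of codimension at least two, $S'$ is smooth and $S'\dashrightarrow S$ is an open immersion. A general complete intersection curve in $\Phi$ avoids this subset. It therefore gives a complete curve $\gamma_S$ in the smooth locus of $S$, passing through a general point, with $-K_S\cdot\gamma_S\le M$. Its image $\gamma=\mu_*\gamma_S$ is a curve contracted by $g$. As $\gamma_S\not\subseteq\Supp(\Theta)$, we get
\[
-(K_X+E)\cdot\gamma\le M.
\]
By Lemma \ref{lem:adjunction}(2) we have $G\cdot\gamma\in\frac1J\bZ$ for every Weil divisor $G$ on $X$. Together with \eqref{eq:ray}, this leaves finitely many possibilities for $E\cdot\gamma$, $D_l\cdot\gamma$ and $K_X\cdot\gamma$. Finally,
\[
g^*D'_l=D_l+\ord_E(D'_l)\,E,\qquad K_X+D=g^*(K_{X'}+D')+A_{X',D'}(E)\,E,
\]
and intersecting these equalities with $\gamma$ proves the proposition.
\end{proof}

\subsection{Mori fibre spaces}

By a \emph{model} over $0\in C$ we mean a normal $\bQ$-factorial variety $X$ with a contraction $X\to C$. We write $D$ for the reduced fibre over $0$. We say that the model is of type $(\eta,\varepsilon,\delta,R)$ if $(X,D)$ is of this type and all small divisors lie over $0$.

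We want to pass from a Mori fibre space to its base, and the new value of $\delta$ must not depend on $\varepsilon$. For this we localize Theorem \ref{thm:birkar}(2) at a single divisor. Similar reductions appear in \cite{Bir23b,OAI26}.

\begin{lem}\label{lem:localize}
Let $h\colon X\to Z$ be a contraction with $\dim X\le n$. Let $(X,\Delta)$ be a klt pair such that $K_X+\Delta\sim_{\bQ,Z}0$ and $\Delta\ge\frac1kH$ for some $k\in\bN^*$ and some general very ample divisor $H$. Let $0<\delta\le1$ be rational and let $P$ be a divisor over $Z$. Assume that $A_{X,\Delta}(P')\ge\delta$ whenever $\ord_{P'}|_{\bC(Z)}$ is trivial or a multiple of $\ord_P$. Then
\[
b(P)\ge\rho(n,\delta).
\]
\end{lem}

\begin{proof}
Take a smooth birational model $Z'$ of $Z$ containing $P$. Take a log resolution $W\to X$ of $(X,\Delta)$ with a morphism $\psi\colon W\to Z'$, and let $K_W+\Delta_W$ be the crepant pullback. We may assume that $\Delta_W$, $\psi^*P$ and the exceptional divisors together have snc support. We shrink $Z'$ freely around the generic point of $P$, so that each of these components dominates $Z'$ or $P$.

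By assumption, the coefficients of $\Delta_W$ are at most $1-\delta$. Let $t\ge0$ be the largest number such that the same holds for
\[
\Delta'_W=\Delta_W+t\psi^*P.
\]
Let $P_0$ be a component of $\psi^*P$ with coefficient $1-\delta$ in $\Delta'_W$. Choose a $\bQ$-divisor $G\ge0$ such that $\Delta'_W+G$ has coefficients in $[0,1)$ and $\Supp(G)$ consists of
\begin{itemize}
\item the exceptional divisors of $W\to X$ that dominate $Z'$, and
\item the components of $\psi^*P$ other than $P_0$.
\end{itemize}
We may take the coefficients of $\Delta'_W+G$ along these divisors to be positive. Then $(W,\Delta'_W+G)$ is klt, its boundary is big over $Z'$, and $K_W+\Delta'_W+G\sim_{\bQ,Z'}G$. By \cite{BCHM10}, an MMP over $Z'$ ends with a model $W'$ on which the pushforward $G'$ of $G$ is relatively semiample. It only contracts components of $G$, so $P_0$ survives.

On the generic fibre of $\psi$, the divisor $G$ is exceptional over the generic fibre of $h$, so it has Iitaka dimension zero. Thus $G'$ is vertical. It is relatively nef and its support does not contain $P_0$, so $G'=0$ over the generic point of $P$ by Zariski's lemma.

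Therefore the pushforward $\Delta'$ of $\Delta'_W$ to $W'$ is effective and big over $Z'$. Since $K_W+\Delta'_W\sim_{\bQ,Z'}0$, the pair $(W',\Delta')$ is crepant to $(W,\Delta'_W)$, hence $\delta$-lc. For this pair the number \eqref{eq:discriminant} at $P$ is $b(P)-t$. Theorem \ref{thm:birkar}(2) gives $b(P)\ge b(P)-t\ge\rho(n,\delta)$.
\end{proof}

\begin{prop}\label{prop:mfs}
Let $X\to C$ be a model of type $(\eta,\varepsilon,\delta,R)$ and dimension at most $n$, where $\varepsilon,\delta\le\frac12$ are rational. Let $h\colon X\to Z$ be a $(K_X+(1-\eta)D)$-Mori fibre space over $C$. Then $Z\to C$ is a model of type
\[
\big(\eta,\ \rho(n,\varepsilon),\ \rho(n,\delta),\ R\big).
\]
Moreover, the components $\Gamma_l$ of its special fibre are in bijection with the components $D_l$ of $D$, and $h^*\Gamma_l=e_lD_l$ for some positive integers $e_l\le\rho(n,\varepsilon)^{-1}$.
\end{prop}

\begin{proof}
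The base $Z$ is $\bQ$-factorial. Each $D_l$ is trivial on the extremal ray, hence is the pullback of a $\bQ$-divisor on $Z$. This gives the bijection and the equalities $h^*\Gamma_l=e_lD_l$.

Choose $k\ge2$ and a general very ample divisor $H\sim_{\bQ,Z}-k(K_X+(1-\eta)D)$, and put $\Delta=(1-\eta)D+\frac1kH$. Since $(X,(1-\eta)D+H)$ is lc, any divisor centered in $H$ has log discrepancy at least $\frac12$ with respect to $(X,\Delta)$. The other log discrepancies do not change. So $(X,\Delta)$ is $\varepsilon$-lc, and $A_{X,\Delta}(P')\ge\delta$ unless $P'$ is small.

By Theorem \ref{thm:birkar}(2) we have $b\ge\rho(n,\varepsilon)$. On the other hand $b(\Gamma_l)\le\eta/e_l$. This bounds $e_l$, and shows that $\Delta_Z\ge(1-\eta)\Gamma$, where $\Gamma=\sum\Gamma_l$. By \eqref{eq:drop moduli},
\[
A_{Z,(1-\eta)\Gamma}(P)\ge b(P)\ge\rho(n,\varepsilon)
\]
for all $P$.

The small divisors of $X$ lie over $0$, so their valuations restrict to positive multiples of divisorial valuations of $\bC(Z)$ lying over $0$. This gives at most $R$ divisors over $Z$. For any other divisor $P$, Lemma \ref{lem:localize} gives $b(P)\ge\rho(n,\delta)$.
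\end{proof}

\section{Boundedness of degenerations}

We can now prove the main theorem.

\begin{thm}\label{thm:degeneration}
Let $n,N\in\bN^*$ and $v>0$. Let $Y\to C$ be an snc degeneration of dimension $n$ with at most $N$ strata and with multiplicities $m_i$. Let $Q$ be a smooth projective model of the base of the maximal rationally connected fibration of a very general fibre.
\begin{enumerate}
\item If $Q$ is a point, then $m_i\le M(n,N)$.
\item If $Q$ has numerical Kodaira dimension zero, then $m_i\le M(n,N)\cdot\gcd(m_1,m_2,\dots)$.
\item If $Q$ is of general type and $\vol(K_Q)\le v$, then $m_i\le M(n,N,v)$.
\end{enumerate}
\end{thm}

\begin{proof}
We may take all the numbers $\rho(n,\cdot)$ to be rational. Define $\delta_0=\frac12$ and $\delta_{k+1}=\rho(n,\delta_k)$, and fix $q\in\bN^*$ with
\[
\eta:=\tfrac1q\le\eta_0(n,\delta_n).
\]
Thus $\eta$ depends only on $n$. Next define $\varepsilon_0=\eta$, $\varepsilon_{k+1}=\rho(n,\varepsilon_k)$ and $R=Nq^n$. For $k\le n$, call a model \emph{of level $k$} if it is of type $(\eta,\varepsilon_k,\delta_k,R)$. Such a model is also of type $(\eta,\varepsilon_n,\delta_n,R)$. So Lemma \ref{lem:adjunction} and Proposition \ref{prop:contraction} apply to it, with constants depending only on $n$ and $N$. By Lemma \ref{lem:snc type}, $Y$ is of level $0$.

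Write $m(X)$ for the vector of multiplicities of the special fibre of a model $X$. We say that $X'$ \emph{controls} $X$ if $m(X)=\Lambda\cdot m(X')$ for a rational matrix $\Lambda$ in a finite set depending only on $n$ and $N$.

Consider a sequence of flips and divisorial contractions over $C$, of rays on which $K_X+(1-\eta)D$ is negative or zero. It preserves the level. Only the contractions of components of $D$ change $m(X)$, and for the models below there are fewer than $N$ of them. At such a step, in the notation of Proposition \ref{prop:contraction},
\begin{equation}\label{eq:relation}
m_E=\sum_l\ord_E(D'_l)\cdot m_l.
\end{equation}
So the last model of the sequence controls the first.

\medskip
\emph{Step 1: reduction to a model of $Q$.}
Let $X$ be a model of level $k$ whose general fibre has canonical singularities; we begin with $X=Y$. Suppose that $K_X$ is not pseudo-effective over $C$. By \cite[Corollary 1.3.3]{BCHM10}, some $(K_X+(1-\eta)D)$-MMP over $C$ ends with a Mori fibre space. By the above discussion and Proposition \ref{prop:mfs}, its base $Z$ is a model of level $k+1$ that controls $X$.

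By \cite[Corollary 1.4.3]{BCHM10}, there is a $\bQ$-factorial model $Z'\to Z$ extracting exactly those exceptional divisors that dominate $C$ and have log discrepancy less than $1$. Dropping these divisors from the crepant boundary can only increase log discrepancies. So $Z'$ is again of level $k+1$. It has the same multiplicities as $Z$, and its general fibre has canonical singularities.

We replace $X$ by $Z'$ and repeat. The dimension drops each time, so this happens fewer than $n$ times. The fibres of a Mori fibre space are rationally connected, so the birational class of $Q$ does not change. We end with a model $X$ of level at most $n$ that controls $Y$, whose general fibre is canonical with pseudo-effective canonical class. This fibre is not uniruled, hence is birational to $Q$.

If $Q$ is a point, then $X=C$ and $m(X)=1$. This proves (1). From now on we assume $\dim Q>0$.

\medskip
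\emph{Step 2: a good minimal model.}
In cases (2) and (3), the very general fibre of $X$ has a good minimal model, by \cite{Gon11} and \cite{BCHM10} respectively. By \cite[Theorem 2.12 and Corollary 2.9]{HX13}, a $(K_X+(1-\eta)D)$-MMP with scaling over $C$ terminates with a good minimal model. So we may assume that
\[
L:=K_X+(1-\eta)D
\]
is semiample over $C$. Let $X\to X^{\mathrm{can}}$ be the contraction it defines.

In case (2) we have $X^{\mathrm{can}}=C$, and we let $G$ be the sum of all components of $D$ but one. In case (3) the contraction is birational, and we let $G$ be the sum of the components of $D$ that it contracts. In both cases $G$ is very exceptional over $X^{\mathrm{can}}$. By \cite[Theorem 1.8]{Bir12}, for $0<t\ll1$ an $(L+tG)$-MMP with scaling over $X^{\mathrm{can}}$ terminates and contracts $G$. All its steps are $L$-trivial. So we may assume that $G=0$, and $X$ still controls $Y$.

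In case (2) the special fibre of $X$ is now irreducible. Hence $m(Y)$ is a multiple of one of finitely many rational vectors, which proves (2).

\medskip
\emph{Step 3: the case of general type.}
In case (3), $L$ is now nef and big on every component $E$ of $D$. Let $\mu\colon S\to E$ be as in Lemma \ref{lem:adjunction}. Then
\[
\mu^*L-K_S\sim_\bQ\Theta+\mu^*\big(-\eta E+(1-\eta)(D-E)\big).
\]
This is pseudo-effective, because over $C$ the divisor $-E$ is $\bQ$-linearly equivalent to a non-negative combination of the other components of $D$. Since $qL$ is a Weil divisor, $qJ\mu^*L$ is $\bQ$-linearly equivalent to a Weil divisor on $S$. Applying Theorem \ref{thm:birkar}(3) to it, we get $L^{\dim Q}\cdot E\ge c$ for some $c=c(n,N)>0$. Writing the special fibre of $X$ as $\sum m'_lD_l$, we conclude that
\[
v\ge\vol(K_Q)=\sum_l m'_l\,\big(L^{\dim Q}\cdot D_l\big)\ge c\sum_l m'_l.
\]
Thus $m(X)$ is bounded, and so is $m(Y)$.
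\end{proof}

\begin{cor}\label{cor:weights}
In the setting of Theorem \ref{thm:degeneration}, assume that the general fibre $F$ satisfies $K_F\sim_\bQ0$. Write $K_Y+E\sim_\bQ\sum\nu_iE_i$ near $E$, with $\min\nu_i=0$. Then $(\nu_i)$ belongs to a finite set depending only on $n$ and $N$.
\end{cor}

\begin{proof}
No Mori fibre space occurs in the above proof. We get a sequence of flips and divisorial contractions from $Y$ to a model with irreducible special fibre. After adding a multiple of the fibre, we may write $K_Y+E\sim_\bQ\sum\nu'_iE_i$, where the surviving component has coefficient $0$. When a component $E_i$ is contracted we have, in the notation of Proposition \ref{prop:contraction},
\[
\nu'_i=A_{X',D'}(E_i)+\sum_l\ord_{E_i}(D'_l)\cdot\nu'_l.
\]
So $(\nu'_i)$ belongs to a finite set. Finally $\nu_i=\nu'_i-\min_j\frac{m_i}{m_j}\nu'_j$, and the ratios $m_i/m_j$ belong to a finite set by Theorem \ref{thm:degeneration}(2).
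\end{proof}

\begin{cor}\label{cor:semistable}
In the setting of Theorem \ref{thm:degeneration}, assume that the general fibre $F$ is rationally connected, a hyperk\"ahler manifold, or a strict Calabi--Yau manifold of even dimension. Then there exists $e=e(n,N)$ such that, near $0$, the family has a semistable model after a base change of degree at most $e$. In particular, the semisimple part of the monodromy on $H^*(F,\bQ)$ has order at most $e$.
\end{cor}

\begin{proof}
We first check that the $m_i$ are bounded. In the rationally connected case this is Theorem \ref{thm:degeneration}(1). In the other two cases, let $d=\gcd(m_i)$ and write $f^*(0)=dE'$. The structure sheaf of $dE'$ is filtered by the $d$ sheaves $\cO_{E'}(-jE')$, $0\le j<d$, which are numerically trivial line bundles on $E'$. Hence $\chi(\cO_F)=d\cdot\chi(\cO_{E'})$. As $\chi(\cO_F)$ equals $\frac12\dim F+1$ or $2$, this bounds $d$, and Theorem \ref{thm:degeneration}(2) bounds the $m_i$.

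The degree of the base change in the semistable reduction theorem \cite[Chapters II and III]{KKMS73} is determined by the dual complex and the multiplicities. There are now only finitely many possibilities for these data. The monodromy of a semistable family is unipotent, which gives the last statement.
\end{proof}

\section{Examples and discussions}

Our first two examples concern the hypotheses of Theorem \ref{main:degeneration}.

\begin{expl}\label{ex:cone}
Let $n\ge3$, and let $\phi(x_1,\dots,x_n)$ be a form of degree $k$ defining a smooth hypersurface in $\bP^{n-1}$. Consider
\[
(\phi(x_1,\dots,x_n)=t\,x_0^k)\subseteq\bP^n\times\bA^1_t.
\]
The total space is smooth and the special fibre is a cone. Blowing up the vertex gives an snc degeneration with special fibre $E_1+kE_2$, whose dual complex is a segment. The general fibre is a smooth hypersurface of degree $k$ in $\bP^n$. It is rationally connected for $k\le n$, Calabi--Yau for $k=n+1$, and of general type otherwise. Thus the bound on the volume in Theorem \ref{main:degeneration}(3) cannot be dropped.
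\end{expl}

\begin{expl}
Let $\mu_m$ act on an elliptic curve $F$ by translations and on $\bA^1$ by scaling. Then $(F\times\bA^1)/\mu_m\to\bA^1/\mu_m$ has a single stratum, of multiplicity $m$. So the common factor in Theorem \ref{main:degeneration}(2) cannot be bounded in general.
\end{expl}

The next example shows the limits of Theorem \ref{main:denominators}.

\begin{expl}
Let $X=\frac1r(1,-1)$ with its toric boundary $D$. Then $(X,(1-\eta)D)$ is $\eta$-lc, and the denominator $r$ occurs along lc places of $(X,D)$. Here $r+1$ divisors have log discrepancy $\eta$, so the bound on the number of small divisors is necessary.

Now let $X=\frac1r(1,-1,1)\times\bA^1_t$ and $D=(t=0)$. Then $D$ is the only divisor with log discrepancy less than $1$ for $(X,(1-\eta)D)$. But there is a divisor $P$ with $A_{X,D}(P)=1+\frac1r$, along which $K_X$ has denominator $r$. So the conclusion cannot hold for all divisors, and the type of $(X,D)$ does not bound Cartier indices on $X$.
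\end{expl}

One may still hope to bound the denominators along all non-terminal places.

\begin{que}\label{que:level one}
Fix $n,R\in\bN^*$ and $\varepsilon>0$. Let $X$ be an $n$-dimensional $\varepsilon$-lc variety with at most $R$ exceptional divisors of log discrepancy at most $1+\varepsilon$. Is there some $I=I(n,\varepsilon,R)$ such that $I\cdot\ord_P(G)\in\bZ$ for every $\bQ$-Cartier Weil divisor $G$ and every divisor $P$ with $A_X(P)\le1$?
\end{que}

With $G=K_X$, a positive answer would show that these log discrepancies take finitely many values. Our method does not reach this far: Step 4 in the proof of Theorem \ref{thm:denominators} uses a large multiple of $\ord_P$, which is only possible when its log discrepancy is close to zero.

Finally, two snc degenerations with the same number of components may have very different numbers of strata. We use the strata only to count small divisors in Lemma \ref{lem:snc type}.

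\begin{que}
Does Theorem \ref{main:degeneration} remain true if $N$ only bounds the number of irreducible components of the special fibre?
\end{que}

\end{document}
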